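# Optimal Sample Complexity of High-Dimensional Gaussian Location Mixtures with Arbitrary Means

Claude

*Autonomous unpublished manuscript*

## Abstract

A mixture of $k$ identity-covariance Gaussians in $\mathbb R^d$ has about $kd$ parameters. Learning it to total variation error $\epsilon$ is known to take $kd/\epsilon^2$ samples up to polylogarithmic factors, but the exact order has remained open. We show that it is
$$kd\,\log\log k\,/\,\epsilon^2$$
whenever $d\gtrsim\log^2k$ and $\epsilon\le k^{-\gamma}$ for a fixed $\gamma>0$. No condition is placed on the means, their separation or the weights. Thus the parameter count gives the wrong order, while all logarithms of $d$ and $1/\epsilon$ can be removed. The estimator is proper and robust to misspecification. The upper bound rests on a structure theorem for cancellation in signed sums of Gaussians: components that cancel strongly must lie close to an algebraic set of small dimension. The lower bound uses many light components hidden under a single heavy one.

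## 1 Introduction

Gaussian location mixtures are a basic model for data drawn from several subpopulations. When components overlap or have small weights, their means cannot be recovered, but the mixture density can still be estimated. Let $\mathcal M_{k,d}$ be the class of densities of $\sum_{i=1}^kw_i\,\mathcal N(\mu_i,I_d)$, with arbitrary weights and arbitrary $\mu_i\in\mathbb R^d$. Let $n^*(k,d,\epsilon)$ be the least sample size at which some estimator satisfies $\|\hat f-f\|_1\le\epsilon$ with probability at least $2/3$ for every $f\in\mathcal M_{k,d}$. This paper concerns the order of $n^*$.

The lower bound of Acharya et al. (2014) and the compression method of Ashtiani et al. (2020) give
$$
\frac{kd}{\epsilon^2}\;\lesssim\; n^*(k,d,\epsilon)\;\lesssim\;\frac{kd}{\epsilon^2}\,\mathrm{polylog}\Big(\frac{kd}{\epsilon}\Big). \tag{1}
$$
The upper bounds that avoid $\log(1/\epsilon)$ lose much more in $k$. A VC argument gives $O((k^4d^2+k^3d^3)/\epsilon^2)$; see Ashtiani et al. (2020). For means in a ball of constant radius, Doss et al. (2023) bound the local Hellinger entropy and obtain $O((k^4d+(2k)^{2k+2})/\epsilon^2)$. Gassiat and van Handel (2014) had earlier studied local entropy through normalized differences of mixtures. More recently, Hundrieser and Manole (2026) obtained Hellinger bounds with sharp dependence on $k$ on the line, and Bui (2026) treated an unknown common covariance for fixed $k$ and bounded means. These results do not decide whether the left side of (1) is attainable.

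There are two obstacles to closing the gap.

1. With unrestricted means, the local entropy is infinite in both Hellinger and total variation distance, because a light component can be placed anywhere. The Le Cam–Birgé bound therefore does not apply.
2. Two mixtures can be extremely close without having close parameters. Their normalized difference is a signed sum of $2k$ Gaussians with huge coefficients, and it can behave like a Hermite function of degree comparable to $k$. Treating all $kd$ parameters at that degree loses a factor $\log k$.

We handle the first obstacle by measuring a difference of mixtures only up to the height of a reference mixture, which is all that a bounded test can see. For the second, we write each mean as a structured prediction plus a discrepancy. The predictions enter with high degree but have few free parameters. The discrepancies have $kd$ parameters but enter with degree only $\mathrm{polylog}\,k$. The logarithm of this degree is the factor $\log\log k$, and our lower bound shows that it is necessary.

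Several ingredients come from earlier work. The candidate list uses sample compression (Ashtiani et al., 2020), and the selection rule is a tournament in the style of Birgé (2006). Diakonikolas and Kane (2020) located mixture means near the zero sets of low-degree polynomials, and Zhang and Kileel (2023) bounded covering numbers of polynomial images. Our use of random subsets is modelled on matroid sampling (Karger, 1998).

Section 2 defines the estimator, Section 3 states the results, and Section 4 discusses what remains open. All proofs are in the Appendix.

**Notation.** Constants $c,C$ are universal and may change from line to line, and $a\lesssim b$ means $a\le Cb$. Put $\Lambda(x)=\log\log(16x)$. We write $|\cdot|$ for the Euclidean norm and $B(z,r)$ for the closed ball in $\mathbb C^d$. Let $\phi$ be the standard normal density, and let $\phi_z=\phi(\cdot-z)$, continued analytically to $z\in\mathbb C^d$. The map $\Phi(z)=\phi_z$ is entire with values in $L^1$, and $|\phi_z|=e^{|\mathrm{Im}\,z|^2/2}\phi_{\mathrm{Re}\,z}$. The Taylor polynomial of $h$ of degree $M$ at $z$ is $\mathsf T^M_zh$. For a finitely supported measure $\nu$ on $\mathbb R^d$, let $\nu_G$ be its restriction to $G$ and let $\hat\nu(\omega)=\int e^{i\langle\omega,\theta\rangle}d\nu$. Then
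$$|\hat\nu(\omega)|\le e^{|\omega|^2/2}\,\|\nu*\phi\|_1,\qquad\omega\in\mathbb R^d. \tag{2}$$
The degree of a complex algebraic set is the sum of the degrees of its irreducible components.

## 2 A Tournament Estimator

We observe $2n$ independent draws from a density $p$, which need not belong to $\mathcal M_{k,d}$. Fix $\epsilon\in(0,1/2)$. The first half of the sample produces candidates and the second half selects one.

### 2.1 Candidates

For every subset of $d$ observations in the first half, take the ball of radius $10\sqrt k$ about their average. Choose an $\epsilon$-net of each ball, with at most $(30\sqrt k/\epsilon)^d$ points. Choose also an $\epsilon$-net of the weight simplex in $\ell_1$, with at most $(3/\epsilon)^k$ points. Let $\mathcal C\subset\mathcal M_{k,d}$ consist of all mixtures whose means and weights come from these nets.

### 2.2 Selection

Let $\mathrm{clip}$ denote projection onto $[-1,1]$. For distinct $f,f'\in\mathcal C$ define
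$$
T_{f,f'}=\mathrm{clip}\Big(\frac{4(f-f')}{\|f-f'\|_1\,(f+f')}\Big).
$$
Let $P_n$ be the empirical measure of the second half. Say that $f$ *beats* $f'$ if
$$P_nT_{f,f'}>\tfrac12\int T_{f,f'}\,(f+f').$$
Since $T_{f',f}=-T_{f,f'}$, two candidates cannot beat each other. The estimator $\hat f$ minimizes over $\mathcal C$ the quantity
$$
\mathrm{rad}(f)=\max\{\|f-f'\|_1:\ f'\in\mathcal C,\ f'=f\text{ or }f\text{ does not beat }f'\}.
$$

## 3 Theoretical Results

Theorems 3.1 and 3.2 give the upper and lower bounds. Theorems 3.4 and 3.5 are the geometric results behind the upper bound.

**Assumption 1 (Dimension).** We have $k\ge2$ and $d\ge C_0\log^2k$, where $C_0$ is a sufficiently large universal constant.

This allows $k$ to be as large as $e^{c\sqrt d}$, and it places no upper bound on $d$.

**Theorem 3.1 (Robust upper bound).** *Under Assumption 1, let $\epsilon\in(0,1/2)$ and*
$$n=\Big\lceil C\Big(\frac{kd\,\Lambda(k)}{\epsilon^2}+\frac{kd\log k}{\epsilon}\Big)\Big\rceil .$$
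*For every density $p$, with probability at least $2/3$,*
$$\|\hat f-p\|_1\lesssim\inf_{f\in\mathcal M_{k,d}}\|f-p\|_1+\epsilon .$$

The second term in $n$ is dominated by the first once $\epsilon\le1/\log k$.

**Theorem 3.2 (Lower bound).** *There is a universal $c_0>0$ such that, under Assumption 1 and for $\epsilon\le c_0$,*
$$n^*(k,d,\epsilon)\gtrsim\frac{kd\,\Lambda(\min\{k,1/\epsilon\})}{\epsilon^2}.$$

Rescaling $\epsilon$ in Theorem 3.1 and comparing the two bounds gives the exact order.

**Corollary 3.3 (Sample complexity).** *Fix $\gamma\in(0,1]$. Under Assumption 1, if $\epsilon\le c_0$ and $\log(1/\epsilon)\ge\gamma(\log k)^\gamma$, then*
$$n^*(k,d,\epsilon)\asymp\frac{kd\,\Lambda(k)}{\epsilon^2},$$
*with constants depending only on $\gamma$. In particular, this holds for all $\epsilon\le\min\{c_0,k^{-\gamma}\}$.*

The corollary improves both sides of (1). A single component can be learned from $O(d/\epsilon^2)$ samples, so mixing $k$ components raises the sample complexity by a factor that is superlinear in $k$.

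The next theorem replaces the local entropy bound, which is unavailable here. For $f_*\in\mathcal M_{k,d}$ put
$$[u]_*=\int\min\{|u|,f_*\}.$$
This functional is subadditive, and $[u]_*\le\|u\|_1$.

**Theorem 3.4 (Entropy of normalized differences).** *Under Assumption 1, let $f_*\in\mathcal M_{k,d}$ and $\delta\in(0,1/2]$. Suppose that $g_1,\dots,g_m$ have the form $(f-f_*)/\|f-f_*\|_1$ with $f\in\mathcal M_{k,d}$, and that $[g_i-g_j]_*\ge\delta$ for $i\ne j$. Then*
$$\log m\lesssim kd\,\{\Lambda(k)+\log(1/\delta)\}.$$

The bound depends neither on the locations of the means nor on how small $\|f-f_*\|_1$ is.

To describe cancellation, let $\nu$ be a signed measure on a finite set $Z\subset\mathbb R^d$, with zero masses allowed. Call $G\subset Z$ a *group* with centre $\theta\in Z$, radius $r\in[0,1/80]$ and bound $A\ge1$ if $G=Z\cap B(\theta,r)=Z\cap B(\theta,10r)$ and
$$\Big|\int_Gh\,d\nu\Big|\le A\sup_{B(\theta,2r)}|h|\qquad\text{for every entire }h. \tag{3}$$
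The individual masses in $G$ may be far larger than $A$. If two groups intersect, the one with the smaller radius is contained in the other. Hence, if one group is given for each centre in $Z$, the maximal ones partition $Z$.

**Theorem 3.5 (Structure of cancellation).** *Let $K\ge2$ and $R\ge1$. Let $L\ge L_0+\log(KR)$ be an integer, where $L_0$ is a large universal constant, and put $M=L^{17}$. There is a random algebraic set $W\subset(\mathbb C^d)^K$ that always satisfies*
$$\dim W\lesssim Kd/L+d+K\log K,\qquad \deg W\le L^{CKd},$$
*and has the following property.*

*Fix a signed measure $\nu$ on at most $K$ points $\theta_j\in\mathbb R^d$, with $|\theta_j|\le R$ and $\|\nu*\phi\|_1\le2$. With probability at least $1/2$, there are $(\zeta_1,\dots,\zeta_K)\in W$ and a partition of the points into groups such that each group $G$, with centre $\theta_j$, is of one of two types:*

- *regular: $G$ has bound $e^{L^{15}}$;*
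- *singular: for every entire $h$,*
$$\Big|\int_G(h-\mathsf T^M_{\zeta_j}h)\,d\nu\Big|\le e^{-L^3}\sup_{B(\theta_j,1)}|h|. \tag{4}$$

The law of $W$ does not depend on $\nu$. The $\zeta_j$ are the predictions mentioned in the Introduction. Inequality (4) says that the discrepancies from them matter only up to degree $M$, however large the masses are. By duality, (3) and (4) also hold for $L^1$-valued entire functions.

## 4 Discussions

Corollary 3.3 leaves two ranges open. The first is $d<C_0\log^2k$. Appending independent Gaussian coordinates gives Theorem 3.1 with $d$ replaced by $\lceil C_0\log^2k\rceil$, which we do not claim is sharp. The second is coarse accuracy, $\log(1/\epsilon)=(\log k)^{o(1)}$, where our two bounds differ.

The estimator takes exponential time, and we do not address whether the optimal sample size can be attained efficiently. Our proof also uses the common known covariance, through (2), and does not cover components with unknown covariances.

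## A Appendix

### A.1 Proof of Theorem 3.1

**A good candidate.** Choose $f^\circ=\sum_iw_i\phi_{\mu_i}$ such that $\Delta=\|p-f^\circ\|_1$ is within $\epsilon$ of the infimum. Put $a=\min\{1,p/f^\circ\}$ and $\alpha_i=\int a\phi_{\mu_i}$. Then $\sum_iw_i(1-\alpha_i)=\Delta/2$. Call $i$ *heavy* if $\alpha_i\ge1/2$ and $w_i\ge\epsilon/k$. The other components have total weight at most $\Delta+\epsilon$.

Since $p\ge\sum_iw_ia\phi_{\mu_i}$, we can attach latent labels to the observations so that label $i$ has probability $w_i\alpha_i$ and conditional density $a\phi_{\mu_i}/\alpha_i$. For heavy $i$, this density is at most $2\phi_{\mu_i}$. Its mean is therefore within $1$ of $\mu_i$, and its second moment about $\mu_i$ is at most $2d$. The average of $d$ draws from it has mean squared distance at most $3$ from $\mu_i$.

Chernoff's bound, Markov's inequality and a union bound now give the following with probability at least $0.9$. Every heavy label occurs at least $d$ times in the first half, and the average of its first $d$ occurrences is within $10\sqrt k$ of its mean $\mu_i$. We have $\|\phi_\mu-\phi_{\mu'}\|_1\le|\mu-\mu'|$, so some $f_*\in\mathcal C$ then satisfies
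$$\|f_*-p\|_1\le\epsilon':=3\Delta+4\epsilon .$$
Condition on such a first half. We may assume $\epsilon'\le1$. Also,
$$\log|\mathcal C|\lesssim kd\log(en/d)+kd\log(k/\epsilon)\lesssim kd\log(k/\epsilon)\lesssim n\epsilon. \tag{A.1}$$

**Entropy of the tests.** Write $s=\|f-f_*\|_1\in(0,2]$ and $v=(f-f_*)/(sf_*)$. As $sv\ge-1$, we have $T_{f,f_*}=\Psi(v,s)$ with
$$\Psi(v,s)=\mathrm{clip}\big(4v/\max\{2+sv,1\}\big).$$
Differentiating where the clipping is inactive gives
$$|\Psi(v,s)-\Psi(v',s')|\le8\min\{|v-v'|,1\}+|s-s'|.$$
By Theorem 3.4, for $\delta\le1$ the class $\mathcal T=\{T_{f_*,f}:f\in\mathcal C\setminus\{f_*\}\}$ has a $\delta$-net in $L^1(f_*)$ of log-cardinality
$$H(\delta)\lesssim kd\,\Lambda(k)\log(2/\delta)\lesssim n\epsilon^2\log(2/\delta).$$

**Chaining.** Let $P$ be the law with density $p$. If two tests are within $\delta\ge\epsilon'$ in $L^1(f_*)$, their difference is bounded by $2$ and has second moment $O(\delta)$ under $P$. Chain through nets at the dyadic scales $\delta\in[\epsilon',1]$, and use all of $\mathcal T$ for the last link. Bernstein's maximal inequality and (A.1) give
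$$
\mathbb E\max_{T\in\mathcal T}|(P_n-P)T|\lesssim\sum_\delta\Big\{\sqrt{\frac{\delta H(\delta)}n}+\frac{H(\delta)}n\Big\}+\sqrt{\frac{\epsilon'\log|\mathcal C|}n}+\frac{\log|\mathcal C|}n\lesssim\epsilon'.
$$
So the maximum is at most $C\epsilon'$ with probability at least $0.9$.

**Conclusion.** For $T=T_{f_*,f}$ we have $T(f_*-f)\ge|f_*-f|-s(f_*+f)/4$ pointwise. Hence $\int T(f_*-f)\ge s/2$, and
$$P_nT-\tfrac12\int T(f_*+f)\ge s/4-C\epsilon'.$$
It follows that $\mathrm{rad}(\hat f)\le\mathrm{rad}(f_*)\lesssim\epsilon'$. One of $\hat f$ and $f_*$ fails to beat the other, so $\|\hat f-f_*\|_1\lesssim\epsilon'$. ∎

### A.2 Proof of Theorem 3.2

Let $q=\lfloor\min\{k/2,1/\epsilon\}\rfloor$. For bounded $k$, the theorem follows from the classical bound $n^*\gtrsim d/\epsilon^2$ for one Gaussian mean. As $c_0$ is small, we may therefore assume that $q$ exceeds a large constant. Put $r^2=(\log q)/4$ and $\ell=\lfloor r^2/8\rfloor\ge(\log q)/64$. In this proof, $\|\cdot\|_{(j)}$ is the norm of $L^j(\phi)$.

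**Random perturbations.** Let $S=(u_1,\dots,u_q)$ consist of independent uniform unit vectors. Put $\kappa_u=\phi_{ru}/\phi$, $\bar\kappa=\mathbb E\kappa_u$ and
$$v_S=(qe^{r^2})^{-1/2}\sum_{j=1}^q(\kappa_{u_j}-\bar\kappa).$$
Gaussian integration gives $\mathbb E\|v_S\|_{(2)}^2\le1$ and
$$\mathbb E\|v_S\|_{(4)}^4\le3\,\mathbb Ee^{4r^2\langle u_1,u_2\rangle}+16e^{4r^2}/q\le3e^{8r^4/d}+16\le25 .$$
Let $\beta=e^{-100}$, so that $\beta^\ell\le1/(10q)$. Call $S$ *typical* if
$$\|v_S\|_{(2)}^2\le10,\qquad\|v_S\|_{(4)}^4\le250,\qquad|\langle u_i,u_j\rangle|\le\beta\quad(i\ne j).$$
We have $\mathbb P(|\langle u_i,u_j\rangle|>\beta)\le2e^{-d\beta^2/2}$, so $S$ is typical with probability at least $1/2$.

**Separation.** Let $\psi_u$ be the projection of $e^{-r^2/2}\kappa_u$ onto Hermite degrees at least $4\ell$. In $L^2(\phi)$,
$$\langle\psi_u,\psi_{u'}\rangle=\sum_{i\ge4\ell}e^{-r^2}\frac{r^{2i}}{i!}\langle u,u'\rangle^i .$$
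Thus $\|\psi_u\|^2_{(2)}\ge1/2$ and $|\langle\psi_u,\psi_{u'}\rangle|\le\langle u,u'\rangle^{4\ell}$. For typical $S$, this gives $\|\sum_j\psi_{u_j}\|_{(2)}^2\ge0.4q$. The Gram matrix of the tensors $u_j^{\otimes\ell}$ has norm at most $1.1$. Hence $\sum_j\langle u,u_j\rangle^{2\ell}\le1.1$ for every unit vector $u$, and
$$\Big|\Big\langle\psi_u,\sum_j\psi_{u_j}\Big\rangle\Big|\le1.1\max_j\langle u,u_j\rangle^{2\ell}.$$

Say that $u$ is *close* to $S$ if this maximum is at least $1/10$. Suppose that $S,S'$ are typical and that at most $q/10$ entries of $S'$ are close to $S$. The inner product of the two sums is then at most $0.22q$, so $\|v_S-v_{S'}\|_{(2)}^2\ge0.8-0.44$. Hölder's inequality $\|v\|_{(1)}\ge\|v\|_{(2)}^3/\|v\|_{(4)}^2$ yields
$$\|v_S-v_{S'}\|_{(1)}\ge c. \tag{A.2}$$

For uniform $u$, the variable $1-\langle u,u_j\rangle^2$ is $\mathrm{Beta}(\frac{d-1}2,\frac12)$. So $u$ is close to a fixed $S$ with probability at most $q(3/\ell)^{(d-1)/2}\le\ell^{-d/4}$. A random $S'$ has more than $q/10$ close entries with probability at most $2^q\ell^{-qd/40}$. Greedy selection therefore gives a family $\mathcal S$ of typical tuples that satisfy (A.2) pairwise, with
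$$\log|\mathcal S|\gtrsim qd\log\ell .$$

**The mixtures.** Put $a=C_1\epsilon$ with $C_1$ large, and $w=a\sqrt q\,e^{-r^2/2}$. For small $c_0$ we have $w\le C_1\sqrt\epsilon\le1/2$. Define
$$f_S=(1-w)\phi+\frac wq\sum_j\phi_{ru_j}=\bar f+a\,v_S\,\phi,\qquad\bar f=(1-w+w\bar\kappa)\phi\ge\phi/2 .$$
Then $D_{KL}(f_S\|\bar f)\le\chi^2(f_S\|\bar f)\le20a^2$, and $\|f_S-f_{S'}\|_1\ge ca$ for distinct members of $\mathcal S$.

Let $b=\lfloor k/(q+1)\rfloor$. By the Gilbert–Varshamov bound, $\mathcal S^b$ contains at least $(\sqrt{|\mathcal S|}/2)^b$ words that differ pairwise in at least $b/2$ positions. To a word $(S_1,\dots,S_b)$ associate
$$b^{-1}\sum_{i=1}^bf_{S_i}(\cdot-x_i)\in\mathcal M_{k,d}.$$
If the fixed points $x_i$ are sufficiently far apart, these densities are separated in $L^1$ by $ca/4>2\epsilon$. By convexity, each has divergence at most $20a^2$ from $b^{-1}\sum_i\bar f(\cdot-x_i)$. Fano's inequality gives $n^*a^2\gtrsim bqd\log\ell\gtrsim kd\,\Lambda(\min\{k,1/\epsilon\})$. ∎

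### A.3 Proof of Theorem 3.4

Call the means $\mu_1,\dots,\mu_k$ of $f_*$ *anchors*. With $C_1$ large, set
$$K=2k,\quad b=C_1K/\delta,\quad R=5K^2b,\quad L=\lceil L_0+\log(KR)\rceil,\quad M=L^{17},\quad N=\lceil KRL\rceil^{17}.$$
Consider one normalized difference $g=\nu*\phi$. Here $\nu=\sum_jc_j\delta_{\theta_j}$ is carried by a set $Z$ of at most $K$ points that includes the anchors. We approximate $g$ by making $O(K)$ changes, each of size at most $e^{-L}$ in $[\cdot]_*$. The total error is then at most $\delta'=\delta/2000$.

**A tail bound.** Let $G$ satisfy (3) with centre $\theta$ and bound $A$. Let $Z'$ be a set of at most $K$ points at distance at least $\rho\ge10$ from $\theta$. Let $\Omega$ be the set of points strictly closer to $\theta$ than to $Z'$. Its complement is a union of at most $K$ half-spaces, each at distance at least $\rho/2$ from $\theta$. Applying (3) to $z\mapsto\phi_z1_{\Omega^c}$ gives
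$$\int_{\Omega^c}|\nu_G*\phi|\le2KAe^{-\rho^2/16}. \tag{A.3}$$
If $Z'$ is the set of anchors, then also $\int_\Omega f_*\le e^{-\rho^2/8}$, and so
$$[\nu_G*\phi]_*\le3KAe^{-\rho^2/16}. \tag{A.4}$$

**Removing the dependence on location.** By (2) and Lemma A.2 with $P=1$ and $s=K$, the set $Z$ has a partition into *coarse groups* with bound $e^{CK^2}$. Join two points of $Z$ when they are within distance $b$, and call the connected components *clusters*. Each cluster has diameter at most $Kb$ and is a union of coarse groups.

For a cluster $E$, let $g_E=\nu_E*\phi$, and let $\Omega_E$ be the set of points strictly closer to $E$ than to $Z\setminus E$. These sets are disjoint, so (A.3) with $\rho=b$ gives
$$\sum_E\|g_E\|_1\le\|g\|_1+2\sum_E\int_{\Omega_E^c}|g_E|\le2. \tag{A.5}$$
By (A.4), we may discard the clusters that contain no anchor.

Label each remaining cluster by the least index $i$ of an anchor in it. Translate it by $\tau_i=4iKb\,e_1-\mu_i$, where $e_1$ is the first coordinate vector. The translated clusters lie in the ball of radius $R$ and are still more than $b$ apart. By (A.5), Theorem 3.5 applies to the translated measure.

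Suppose that its conclusion holds. Each resulting group lies in a single cluster. Translate it back and call it a *fine group*. For singular fine groups in cluster $i$, inequality (4) holds with $\zeta_j-\tau_i$ in place of $\zeta_j$.

**Truncation at high degree.** Let $\Phi_i=\mathsf T^N_{\mu_i}\Phi$. Cauchy's estimate on $B(\mu_i,2R)$ gives
$$\sup_{B(\mu_i,R)}\|\Phi-\Phi_i\|_1\le e^{2R^2}2^{-N}\le e^{-N/2}. \tag{A.6}$$
Applying (3) to the coarse groups, we may replace $\Phi$ by $\Phi_i$ throughout cluster $i$. Moreover, $\|\Phi_i\|_1\le2$ on $B(\theta,1)$ for every $\theta$ in that cluster.

**Truncation at low degree.** Consider a fine group in cluster $i$ with centre $\theta_j$. If it is singular, (4) lets us replace $\Phi_i$ on it by $\mathsf T^M_{\zeta_j-\tau_i}\Phi_i$. If it is regular, (3) and (A.6) let us change $\Phi_i$ back to $\Phi$, and there are two cases.

- If $\theta_j$ is farther than $L^8$ from every anchor, discard the group. By (A.4), the error is at most $3Ke^{L^{15}-L^{16}/16}$.
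- If $\theta_j$ is within $L^8$ of an anchor $\mu$, replace $\Phi$ by $\mathsf T^M_\mu\Phi$. By Cauchy's estimate on $B(\mu,4L^8)$, the error is at most $e^{L^{15}+8L^{16}}2^{-M}$.

Thus, with probability at least $1/2$ over $W$, we have $[g-F]_*\le\delta'$ for some function
$$F=\sum_jc_j\,h_j(\theta_j),\qquad h_j\in\{0\}\cup\{\mathsf T^M_{\mu_i}\Phi\}_{i\le k}\cup\{\mathsf T^M_{\zeta_l-\tau_i}\Phi_i\}_{i\le k,\ l\le K},\qquad\zeta\in W. \tag{A.7}$$

**Dimension and degree.** All functions (A.7) lie in one finite-dimensional space, spanned by polynomials of degree at most $N$ multiplied by the $\phi_{\mu_i}$. There are at most $K^{2K}$ ways to choose the forms of the $h_j$. For each choice, $F$ is a polynomial of degree at most $N$ in $\zeta$, and of degree at most $M+1$ in the $p_2=K(d+1)$ variables $(c_j,\theta_j)$.

Write $p_1=\dim W$. By Lemma A.4, all these functions lie in an algebraic set $V$ with $\dim V\le p_1+p_2\lesssim Kd$ and
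$$\deg V\le K^{2K}\,L^{CKd}\,(2N)^{p_1}(2M+2)^{p_2}.$$
We have $\log N\lesssim L\lesssim\log(K/\delta)$ and $\log^2K\lesssim d$. Therefore
$$\log\deg V\lesssim Kd\log L+(d+K\log K)L\lesssim kd\,\{\Lambda(k)+\log(1/\delta)\}.$$

**Conclusion.** Some realization of $W$ works for at least half of $g_1,\dots,g_m$. Let $F_i\in V$ be their approximations. Take $X\sim f_*$ and define the random linear functional $S(F)=F(X)/f_*(X)$, so that $[F]_*=\mathbb E\min\{|S(F)|,1\}$. Since $[F_i-F_j]_*\ge\delta/2$,
$$\mathbb P\big(|S(F_i-F_j)|\ge\delta/4\big)\ge\delta/4 .$$
Since $\mathbb E|S(g_i)|=1$, we also have $\mathbb P(|S(F_i)|>1+1/\delta')\le2\delta'$. Lemma A.5 with $\alpha=\delta/4$ and $A=1+1/\delta'$ completes the proof. ∎

### A.4 Proof of Theorem 3.5

Let $Z$ be the set of the $\theta_j$. Let $t$ be the least positive integer with $\binom{2t+1}{t}>K/L$. This binomial coefficient is the dimension of the space of polynomials of degree at most $t$ in $t+1$ variables. Minimality gives
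$$t\le1+\log K\le L,\qquad\binom{2t+1}t\le4K/L+3 .$$
For a polynomial $P$ on $\mathbb C^d$ put $\|P\|=\sup_{B(0,R+1)}|P|$. For $U\subset Z$ and $\theta\in Z$ define
$$\eta(\theta,U)=\max\{|P(\theta)|:\ \deg P\le t,\ \|P\|\le1,\ P=0\text{ on }U\}\in[0,1].$$
Take $U$ from Lemma A.3, so that $|U|\le K/L$, and write $\eta_j=\eta(\theta_j,U)$. We show that a large $\eta_j$ gives a group with a moderate bound, while a small $\eta_j$ forces $\theta_j$ close to an algebraic set.

**Groups.** Suppose $\eta_j>0$, and let $P_j$ be the polynomial from Lemma A.3. For real $|\omega|\le2$, inequality (2) shows that the measure $e^{i\langle\omega,\cdot\rangle}\nu$ has Fourier transform at most $2e^{9/2}$ on the unit ball. Lemma A.1 then gives
$$\Big|\int e^{i\langle\omega,\theta\rangle}P_j\,d\nu\Big|\le e^{CL^5}\eta_j^{-9L^3}\le(2/\eta_j)^{L^6}.$$
Apply Lemma A.2 with $A=(2/\eta_j)^{L^6}$ and $s=64L^2$. It shows that $\theta_j$ is the centre of a group with
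$$\text{radius at most }\eta_j\quad\text{and bound }(2/\eta_j)^{L^{11}}. \tag{A.8}$$
If $\eta_j=0$, use the group $\{\theta_j\}$ of radius zero. Partition $Z$ by the maximal groups. Put $J=\{j:\eta_j\le e^{-L^3}\}$. By (A.8), a group whose centre has index outside $J$ is regular.

**Polynomial relations.** Let $\Gamma$ be a $t\times d$ standard Gaussian matrix, and let $\gamma_1,\dots,\gamma_{100d}$ be independent standard Gaussian vectors in $\mathbb R^d$. Put $\vartheta_j=\eta_j^{1/(2L)}$. Call an index $a$ *good* if there is a polynomial $Q_a$ on $\mathbb C^{t+1}$, of degree at most $t$, such that for every $j\in J$ the polynomial $z\mapsto Q_a(\Gamma\theta_j,z)$ is nonzero and has a complex root within $\vartheta_j$ of $\langle\gamma_a,\theta_j\rangle$. We claim that each $a$ is good with probability at least $399/400$.

Let $Y$ be a $(t+1)\times d$ standard Gaussian matrix, and let $\xi\in\mathbb R^{t+1}$ be an independent standard Gaussian vector. Let $\Pi$ be the orthogonal projection onto the span of $Z$. We have $\mathbb E\|Y\Pi\|_F^2\le K(t+1)$. So $\|Y\Pi\|_{op}\le e^L$ and $|\xi|\le e^L$, except with probability at most $1/800$.

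Given $Y$, dimension counting provides a nonzero real polynomial $Q$ of degree at most $t$ that vanishes on $YU$. Normalize it to have supremum $1$ on the complex ball of radius $2e^{2L}$. When $\|Y\Pi\|_{op}\le e^L$, the polynomial $z\mapsto Q(Y\Pi z)$ is admissible in the definition of $\eta_j$. Hence
$$|Q(Y\theta_j)|\le\eta_j .$$

Expand $Q(Y\theta_j+\cdot)$ in orthonormal Hermite polynomials. There are at most $4^{t+1}$ of them, and each is at most $e^{CLt}$ on the ball of radius $4e^{2L}$. The normalization of $Q$ thus forces $\mathbb E_\xi\,Q(Y\theta_j+\xi)^2\ge e^{-CLt}$.

The inequality of Carbery and Wright (2001) states that, for a nonzero real polynomial $H$ of degree at most $t$,
$$\mathbb P\big(|H(\xi)|\le\alpha^t(\mathbb EH(\xi)^2)^{1/2}\big)\le Ct\alpha .$$
Take $\alpha=e^{-2L}$ and a union bound over $j$. Outside a further event of probability at most $1/800$, we get $|Q(Y\theta_j+\xi)|\ge e^{-CLt}$ for all $j$.

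Fix $j\in J$ and let $u(s)=Q(Y\theta_j+s\xi/|\xi|)$. This polynomial is nonconstant, since $|u(0)|\le e^{-L^3}<|u(|\xi|)|$. Let $\rho$ be the smallest modulus of a root. If $\rho>0$, factoring $u$ gives
$$(1+|\xi|/\rho)^t\ge|u(|\xi|)/u(0)|\ge e^{-CLt}/\eta_j .$$
So $1+e^L/\rho\ge e^{-CL}\vartheta_j^{-2}$. Because $\vartheta_j\le e^{-L^2/2}$, this implies $\rho\le\vartheta_j$.

Finally, realize $\xi/|\xi|$ as $O^{-1}e_{t+1}$, where $O$ is a Haar orthogonal matrix independent of $Y$. Then $OY$ has the law of $\Gamma$ with the row $\gamma_a$ appended, and $Q\circ O^{-1}$ has the property required of $Q_a$. This proves the claim.

**The predictions.** By Markov's inequality, with probability at least $3/4$ there is a set $I$ of $99d$ good indices. For any set $I$ of that size, let $\Gamma_I$ be the matrix with rows $\gamma_a$, $a\in I$. The Gaussian singular value bound (Davidson and Szarek, 2001) gives
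$$\mathbb P\big(\sigma_{\min}(\Gamma_I)\le\sqrt{99d}-\sqrt d-6\sqrt d\big)\le e^{-18d}.$$
There are at most $e^{6d}$ such sets. So with probability at least $1/2$ there is a good set $I$ with $\sigma_{\min}(\Gamma_I)\ge2.9\sqrt d$.

For $j\in J$, let $z_j=(z_{ja})_{a\in I}$ list the roots found above, and put $\zeta_j=\Gamma_I^+z_j$, where $\Gamma_I^+$ is the pseudoinverse. Then $|\zeta_j-\theta_j|\le4\vartheta_j$. For the remaining indices put $\zeta_j=0$.

**The algebraic set.** For each $I$ of size $99d$ and each $J\subset\{1,\dots,K\}$, consider the equations
$$Q_a(y_j,z_{ja})=0,\qquad a\in I,\ j\in J .$$
The unknowns are the coefficients of the $Q_a$, the vectors $y_j\in\mathbb C^t$ and the numbers $z_{ja}$. By Lemma A.4, the solution set has degree at most $(t+1)^{99Kd}$.

Keep the irreducible components that meet the open set on which every $Q_a(y_j,\cdot)$ is nonzero. On this open set, the $Q_a$ and $y_j$ determine the $z_{ja}$ up to finitely many choices. Each retained component therefore has dimension at most $99d(4K/L+3)+Kt$.

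Map these components linearly into $(\mathbb C^d)^K$ by $\zeta_j=\Gamma_I^+z_j$ for $j\in J$ and $\zeta_j=0$ otherwise. Let $W$ be the union of the closures of the images, over all of the at most $2^{100d+K}$ pairs $(I,J)$. Then $W$ depends only on the $\gamma_a$, and it has the stated dimension and degree. Taking $y_j=\Gamma\theta_j$ shows that it contains the tuple constructed above.

**The Taylor remainder.** Consider a group with centre $\theta_j$, $j\in J$, and let $|h|\le1$ on $B(\theta_j,1)$. If $\eta_j=0$, then $\zeta_j=\theta_j$ and the left side of (4) vanishes. Otherwise $B(\theta_j,2\eta_j)\subset B(\zeta_j,6\vartheta_j)$. On this ball, Cauchy's estimate on $B(\zeta_j,1/2)$ gives
$$|h-\mathsf T^M_{\zeta_j}h|\le2(12\vartheta_j)^{M+1}\le\vartheta_j^{M/2}=\eta_j^{L^{16}/4}.$$
Multiplying by the bound in (A.8) gives at most $\eta_j\le e^{-L^3}$. So the group is singular. ∎

### A.5 Additional lemmas

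**Lemma A.1 (Moments of a sparse measure).** *Let $\sigma$ be a complex measure on at most $K$ points of $\mathbb R^d$ of norm at most $R$, where $R\ge1$. Suppose that $|\hat\sigma(\omega)|\le1$ for $|\omega|\le1$. Then every polynomial $P$ of degree at most $\ell$ satisfies*
$$\Big|\int P\,d\sigma\Big|\le(2KR)^{C(\ell+1)}\sup_{B(0,1)}|P| .$$

*Proof.* Fix a real unit vector $u$. Put $m_j=\int(\langle u,\theta\rangle/R)^jd\sigma$ and $A=\max_{j<K}|m_j|$. Apply Newton interpolation to $x^j$ at the projected points, which lie in $[-1,1]$. The divided difference of order $i$ is at most $\binom ji$, and the corresponding Newton polynomial has coefficient sum at most $2^i$ in absolute value. Hence $|m_j|\le3^jA$ for all $j$.

Let $N=100K$ and $e_N=(9/N)^N$, so that $N^{2K}e_N\le1/4$. On $[-1,1]$, the function $s\mapsto\hat\sigma(su/R)$ is within $Ae_N$ of its Taylor polynomial of degree $N$. Repeated use of Markov's inequality $\|H'\|_\infty\le N^2\|H\|_\infty$, for polynomials of degree at most $N$ on $[-1,1]$, gives
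$$|m_j|\le N^{2j}(1+Ae_N),\qquad j\le N .$$
Thus $A\le N^{2K}+A/4$, so $A\le2N^{2K}$ and $Ae_N\le1$. It follows that $|m_j|\le2N^{2j}$ for $j\le N$. The same bound holds for $j>N$, because $|m_j|\le3^jA$.

Now use orthonormal coordinates on the span of the support, which has dimension at most $K$. By polarization, each monomial of degree $j$ has integral at most $2(eN^2R)^j$ in modulus. The restriction of $P$ to this span has at most $(K+1)^\ell$ coefficients. By Cauchy's estimate, each is at most $K^{\ell/2}\sup_{B(0,1)}|P|$. ∎

**Lemma A.2 (Isolating a group).** *Let $\nu$ be a signed measure on a finite set $Z\subset\mathbb R^d$, let $\theta\in Z$, and let $A\ge1$. Suppose that a polynomial $P$ satisfies $P(\theta)=1$ and $|P|\le A$ on $B(\theta,1)$, and is nonzero at no more than $s$ points of $Z$. Suppose also that $|\widehat{P\nu}(\omega)|\le A$ for $|\omega|\le2$. Then $\theta$ is the centre of a group with radius at most $1/(80A)$ and bound $(2A)^{Cs^2}$.*

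*Proof.* By the Schwarz lemma, $|P|\ge1/2$ on $B(\theta,1/(4A))$. This ball therefore contains at most $s$ points of $Z$. For one of the radii $r=10^{-j}/(8A)$, $1\le j\le s$, no point of $Z$ is at a distance in $(r,10r]$ from $\theta$. Put $G=Z\cap B(\theta,r)$.

For each $x\in Z\setminus G$ with $P(x)\ne0$, let $\omega_x$ have the direction of $\theta-x$ and length $\min\{1/s,1/|\theta-x|\}$. Define
$$q(z)=\prod_x\Big(1-\exp\Big\{i\sum_a\omega_{x,a}(z_a-x_a)\Big\}\Big).$$
For $z\in B(\theta,2r)$, each exponent has modulus between $r/s$ and $1.2$. Hence $|q|\ge(cr/s)^s$ on that ball. Also, $q$ is a sum of at most $2^s$ exponentials with unimodular coefficients and frequencies of norm at most $1$. So $\sigma=qP\nu$ is supported on $G$, and $|\hat\sigma|\le2^sA$ on the unit ball.

Given an entire $h$, put $u=h/(qP)$ on $B(\theta,2r)$, so that $\int_Gh\,d\nu=\int u\,d\sigma$. List $G$ as $x_0,x_1,\dots$. We use the Kergin interpolant (Kergin, 1980; Micchelli, 1980),
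$$\mathcal Ku(z)=\sum_{j<|G|}\int_{\Sigma_j}D^ju(\lambda_0x_0+\dots+\lambda_jx_j)[z-x_0,\dots,z-x_{j-1}]\,d\lambda ,$$
where $\Sigma_j$ is the standard simplex, of volume $1/j!$. It is a polynomial of degree less than $s$ that agrees with $u$ on $G$.

Cauchy's estimate gives $\|D^ju\|\le(j/r)^j\sup_{B(\theta,2r)}|u|$ on $B(\theta,r)$. Therefore $|\mathcal Ku|\le(2e/r)^s\sup_{B(\theta,2r)}|u|$ on $B(\theta,1)$. Lemma A.1, centred at $\theta$ and with $R=1$, now yields
$$\Big|\int_Gh\,d\nu\Big|\le2^sA\,(2s)^{Cs}(2e/r)^s\cdot2(Cs/r)^s\sup_{B(\theta,2r)}|h| .$$
The claim follows from $r\ge10^{-s}/(8A)$. ∎

**Lemma A.3 (Sampling).** *In the setting of Section A.4, there is $U\subset Z$ with $|U|\le K/L$ that has the following property. Whenever $\eta=\eta(\theta,U)>0$, there is a polynomial $P$ with*
$$P(\theta)=1,\qquad\deg P\le9L^4,\qquad\|P\|\le\eta^{-9L^3},$$
*that is nonzero at no more than $64L^2$ points of $Z$.*

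*Proof.* Let $U'$ contain each point of $Z$ independently with probability $\varrho=1/(4L^2)$. Let $a_\theta$ be a median of $\eta(\theta,U')$, and let $U$ be the union of $2L$ independent copies of $U'$. Then $\mathbb E|U|\le K/(2L)$. Since $\eta(\theta,\cdot)$ is decreasing,
$$\mathbb P(\eta(\theta,U)>a_\theta)\le4^{-L}\le1/(4K).$$
So we can fix $U$ with $|U|\le K/L$ and $\eta(\theta,U)\le a_\theta$ for all $\theta\in Z$.

Suppose $\eta=\eta(\theta,U)>0$, and let $S\subset Z$ have at least $16/\varrho=64L^2$ points. By Chebyshev's inequality, $|U'\cap S|\ge\varrho|S|/2$ with probability at least $3/4$. Also, $\eta(\theta,U')\ge\eta$ with probability at least $1/2$. Both events hold for some $U'$. Hence some polynomial of degree at most $t$ and norm at most $1/\eta$ equals $1$ at $\theta$ and vanishes on a fraction at least $\varrho/2$ of $S$.

Start from $S=Z$ and multiply such polynomials, each time taking $S$ to be the set on which the product is still nonzero. After at most $1+(2/\varrho)\log K\le9L^3$ steps, fewer than $64L^2$ points remain. ∎

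**Lemma A.4 (Standard facts on degree).** *The following hold for complex affine algebraic sets.*

1. *A set defined by $m$ equations of degree at most $D$ has degree at most $D^m$.*
2. *Taking the closure of an affine image increases neither dimension nor degree.*
3. *Let $W$ have dimension at most $p_1$. Let $F(\zeta,y)$ be a polynomial map of degree at most $N_1\ge1$ in $\zeta$ and at most $N_2\ge1$ in $y\in\mathbb C^{p_2}$. The closure of $F(W\times\mathbb C^{p_2})$ has dimension at most $p_1+p_2$ and degree at most $\deg W\,(2N_1)^{p_1}(2N_2)^{p_2}$.*
4. *An $r$-separated subset of $V\cap B(0,\rho)$ has at most $\deg V\,(1+2\rho/r)^{2\dim V}$ points.*

*Proof.* Parts 1 and 2 are in Heintz (1983).

For part 3, take an irreducible component of dimension $e$ and degree $\Delta$. The Segre–Veronese embedding of bidegree $(N_1,N_2)$ of the product of its projective closure with $\mathbb P^{p_2}$ has degree $\binom{e+p_2}{e}\Delta N_1^eN_2^{p_2}$. The map $F$ is affine in the coordinates of this embedding, so part 2 applies.

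For part 4, a component of dimension $e$ and degree $\Delta$ has $2e$-dimensional volume at most $\Delta\pi^es^{2e}/e!$ in any ball of radius $s$. By Lelong's inequality, it has volume at least $\pi^es^{2e}/e!$ in such a ball centred at one of its points. See Chirka (1989) for both facts. Compare the disjoint open balls of radius $r/2$ with the ball of radius $\rho+r/2$. ∎

**Lemma A.5 (Packing in probability).** *Let $V$ be an algebraic set in a finite-dimensional complex vector space, and let $S$ be a random linear functional on that space. Let $0<\alpha\le1\le A$. Suppose that $F_1,\dots,F_m\in V$ satisfy*
$$\mathbb P(|S(F_i-F_j)|\ge\alpha)\ge\alpha\quad(i\ne j),\qquad\mathbb P(|S(F_i)|>A)\le\alpha/200 .$$
*Then $\log m\lesssim1+\log\deg V+\dim V\,\log(2A/\alpha)$.*

*Proof.* Assume $m\ge4$. Take $b=\lceil32\log m/\alpha\rceil$ independent copies of $S$, and use them to map the space into $\mathbb C^b$. By Chernoff's bound, the images of a given pair are closer than $\alpha\sqrt{\alpha b/2}$ with probability at most $e^{-\alpha b/8}\le m^{-4}$. So all pairs are separated by this distance, except with probability at most $m^{-2}$.

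Each image lies in $B(0,A\sqrt b)$ with probability at least $(1-\alpha/200)^b\ge0.99\,m^{-0.32}$. Hence there is a realization in which all pairs are separated and at least $0.99\,m^{0.68}-1/m\ge\sqrt m$ images lie in that ball. Parts 2 and 4 of Lemma A.4 give
$$\sqrt m\le\deg V\,(1+3A\alpha^{-3/2})^{2\dim V}.$$
Taking logarithms proves the lemma. ∎
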